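\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cE}{\mathscr{E}}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{Noether normalization for $\ell$-adic sheaves and the number of trace functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

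\begin{abstract}
We prove that, up to an Artin--Schreier twist and a Fourier transform, every perverse sheaf on affine space in positive characteristic is a local system on the whole space. This local system has slopes at most $2$, and its rank is comparable to the complexity of the perverse sheaf. We deduce that perverse sheaves in $n$ variables embed fully faithfully into local systems with bounded slopes on one fixed curve. As a consequence, a quasi-projective variety over $\Ff_q$ carries at most $(cq)^{O(c^2)}$ geometric isomorphism classes of geometrically simple perverse sheaves of complexity at most $c$. The exponent $c^2$ is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The quantitative sheaf theory of Sawin, Forey, Fres\'an and Kowalski \cite{SFFK} attaches a complexity $c(A)$ to each $\ell$-adic complex $A$ on a quasi-projective variety. It bounds the growth of this integer under the six operations, uniformly in the characteristic. It does not say what the sheaves of a given complexity look like, or how many there are.

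Over a finite field $\Ff_q$, there are finitely many geometrically simple ones, up to twist. This is a theorem of Deligne for local systems with bounded ramification \cite{EK}, extended to perverse sheaves in \cite[Cor.\,7.15]{SFFK} and by Hu and Teyssier \cite[Th.\,1.13]{HT1}. On curves, Fouvry, Kowalski and Michel \cite{FKM} proved the bound $O(q^{Bc^6})$ for $q\geq 1265c^9$, with $c$ their conductor and $B$ an absolute constant. In higher dimension we know of no earlier bound that is polynomial in $q$. The support, the singular locus and the wild ramification all vary with the sheaf, and the sphere-packing argument of \cite{FKM} no longer gives a polynomial bound.

In this paper, we give a normal form for perverse sheaves in which the support and the singular locus have disappeared and the wild ramification is bounded by an absolute constant. Only the rank remains. This reduces the counting problem to curves, where it can be solved with the right exponent.

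Let $k$ be an algebraically closed field of characteristic $p>0$. Fix an integer $d\geq 2$ prime to $p$; one may always take $d=2$ or $d=3$. Let $W$ be the space of homogeneous polynomials of degree $d$ on $\Aa^n$. We write $\cL_{\psi(f)}$ for the Artin--Schreier sheaf of a polynomial $f$, and $\FT$ for the Fourier transform.

\begin{theo}[Normalization]\label{th-1}
Let $A\neq 0$ be a perverse sheaf on $\Aa^n_k$. There is a hypersurface $\Delta(A)\subset W$, possibly empty, of degree $\ll c(A)$, such that for every $Q\in W(k)$ outside $\Delta(A)$ we have
\[
\FT(A\otimes\cL_{\psi(Q)})=\cF_Q(A)[n],
\]
where $\cF_Q(A)$ is a local system on the whole of $\Aa^n$. Moreover:
\begin{enumerate}
\item on every line, the slopes of $\cF_Q(A)$ at infinity are at most $d/(d-1)\leq 2$;
\item the rank $e(A)$ of $\cF_Q(A)$ is independent of $Q$, and $e(A)\asymp c(A)$.
\end{enumerate}
The implied constants depend only on $(n,d)$.
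\end{theo}

Both the twist and the Fourier transform are equivalences of categories, so no information is lost. For the constant sheaf, Theorem \ref{th-1} is a form of Deligne's theorem on exponential sums with non-singular leading form \cite[Th.\,8.4]{D1}. For a general sheaf, the Fourier transform is lisse only on a dense open set, and one usually has to stratify the complement as Katz and Laumon do \cite{KL}. Here the complement is empty (see Corollary \ref{cor-sums} for the resulting estimate).

Call $C\subset\Aa^n$ a \emph{test curve} if its closure in $\Pp^n$ is a complete intersection of $n-1$ hypersurfaces of degree $6n+1$, transversal to the hyperplane at infinity, such that the intersection of the first $j$ hypersurfaces is smooth for each $j$. For $n=1$, this means that $C=\Aa^1$.

\begin{theo}[Reduction to one curve]\label{th-2}
Let $C$ be any test curve and let $Q\in W(k)$. On the category of perverse sheaves $A$ with $Q\notin\Delta(A)$, the functor
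\[
A\longmapsto \cF_Q(A)|_C
\]
is exact and fully faithful, and it preserves simple objects. The local system $\cF_Q(A)|_C$ has slopes $<6n$ at infinity.

Taking for $Q$ a geometric generic point of $W$, defined over an algebraically closed field $k'$, gives an exact and fully faithful embedding of the category of all perverse sheaves on $\Aa^n_k$ into that of local systems on $C_{k'}$.
\end{theo}

Now let $X$ be a variety over $\Ff_q$ with a locally closed immersion $u\colon X\to\Pp^n$. Let $N_X(q,c)$ be the number of isomorphism classes of simple perverse sheaves $A$ on $X_{\overline{\Ff}_q}$ that are fixed by Frobenius and satisfy $c_u(A)\leq c$.

\begin{theo}[Counting]\label{th-3}
For all $c\geq 1$, we have
\[
\log N_X(q,c)\ll c^2\log(cq),
\]
with an implied constant that depends only on $n$. Conversely, for all $n\geq1$, $c\geq 1$ and $p$, there are infinitely many powers $q$ of $p$ such that $\log N_{\Pp^n}(q,c)\gg c^2\log q$, with an absolute implied constant.
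\end{theo}

Thus the exponent has the same order of magnitude in every dimension as on the line. The upper bound is uniform in $X$, $p$ and $\ell$. It yields an effective form of Deligne's theorem on the field generated by Frobenius traces (Corollary \ref{cor-field}).

\begin{remark}
Two questions are not settled here. First, the upper bound has the form $q^{O(c^2)}$ only when $q$ exceeds a fixed power of $c$. For smaller $q$ we lose a factor $\log c$ in the exponent, because we must enlarge the field to find $Q$. Second, we do not describe the image of the functor of Theorem \ref{th-2}. We therefore obtain no exact formula for the number of sheaves, such as the one conjectured by Deligne for curves and proved by Yu \cite{Yu} in the unramified case.
\end{remark}

We now describe the approach. The model for Theorem \ref{th-1} is Bernstein's theory of holonomic modules over the Weyl algebra \cite{Be}. There, Noether normalization of the characteristic variety makes such a module finite over a generic Lagrangian subspace, and $e(A)$ corresponds to Bernstein's multiplicity. We use no characteristic variety. Instead, we consider the exponential sums in all the parameters at once and determine their singular locus by cutting it with planes, on which the sums involve only one variable. Generic Artin--Schreier twists were used by Hu and Teyssier \cite{HT1} to obtain local acyclicity for local systems on $\Aa^n$.

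Theorem \ref{th-2} needs a Lefschetz theorem in the presence of wild ramification, of the kind asked for by Deligne. See \cite{KS} for the abelian case, and \cite{ES,HT2} for results in bounded rank. Our rank is unbounded, so we prove the statement that we need, using the Hodge index theorem in the manner of Nori \cite{No} and Bost \cite{Bo}. The count on curves uses Lafforgue's theorem \cite{Laf} and Harder's argument \cite{Ha} on the support of cusp forms.

\subsection*{Outline of the paper}
Section \ref{sec-norm} proves Theorem \ref{th-1}, except for the inequality $c(A)\ll e(A)$. Section \ref{sec-curve} proves this inequality and Theorem \ref{th-2}. Section \ref{sec-count} proves Theorem \ref{th-3}, and Section \ref{sec-app} gives applications.

\subsection*{Notation and conventions}

\subsubsection*{Sheaves}
We fix a prime $\ell\neq p$ and a non-trivial character $\psi\colon\Ff_p\to\Ql^\times$. Sheaves have coefficients in $\Ql$, and functors are derived. A local system is a lisse sheaf. Slopes on curves are breaks in the upper numbering, so that tame sheaves have slope $0$. The Fourier transform is normalized to be an equivalence that preserves perversity \cite[\S1]{Lau}.

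\subsubsection*{Complexity}
Affine spaces carry their standard projective embedding. For a complex $A$ on $\Aa^n$, the complexity $c(A)$ is the maximum over $m$ of the sum of the compactly supported Betti numbers of $A$ on a general affine subspace of dimension $m$. We use the following results of \cite{SFFK}, in which the constants depend only on the dimensions and degrees involved.
\begin{itemize}
\item[(C1)] Inverse and direct images by polynomial maps, restriction from $\Pp^n$ to $\Aa^n$, and twists by $\cL_{\psi(f)}$ increase the complexity at most by a constant factor (Th.\,6.8, Prop.\,6.21, Cor.\,7.7).
\item[(C2)] On $\Aa^n$ or $\Pp^n$, the complexities of the Jordan--H\"older factors of the perverse cohomology sheaves of $A$ have sum $\ll c(A)$ (Th.\,6.15).
\item[(C3)] On $\Aa^n$, the generic rank of $A$ and the degree of the locus where $A$ is not lisse are $\ll c(A)$ (Def.\,3.2, Th.\,6.23).
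\end{itemize}

\subsubsection*{The Euler--Poincar\'e characteristic}
Let $B$ be a perverse sheaf on $\Aa^1$ of generic rank $r$, with slopes $s_1,\dots,s_r$ at infinity. The Grothendieck--Ogg--Shafarevich formula \cite[Th.\,2.2.1.2]{Lau} reads
\begin{equation}\label{eq-gos}
\chi_c(\Aa^1,B)=\sum_{i=1}^r(s_i-1)+\delta(B).
\end{equation}
Here $\delta(B)\geq 0$ is a sum of local terms at points of $\Aa^1$. It vanishes only if $B$ is lisse, and it is unchanged by twisting with a local system of rank one.

\section{Normalization}\label{sec-norm}

\subsection{Sums in one variable}
We denote by $z$ the coordinate on $\Aa^1$.

\begin{lem}\label{lem-one}
Let $B$ be a perverse sheaf on $\Aa^1$, with slopes $s_1,\dots,s_r$ at infinity. There is a finite set $S\subset k$ such that, for every $b\notin S$ and every polynomial $g$ of degree $<d$,
\[
\chi_c(\Aa^1,B\otimes\cL_{\psi(bz^d+g)})=\sum_{i=1}^r\bigl(\max(s_i,d)-1\bigr)+\delta(B).
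\]
This number is positive if $B\neq 0$. In particular, for any complex $B$, the left-hand side is independent of $(b,g)$ for $b$ outside a finite set.
\end{lem}

\begin{proof}
Let $I$ be the inertia group at infinity, and let $M=\bigoplus M_s$ be the slope decomposition of the generic stalk of $B$. For $b\neq 0$, the sheaf $\cL=\cL_{\psi(bz^d+g)}$ has slope $d$, because $p\nmid d$. Hence $M_s\otimes\cL$ has slope $\max(s,d)$ when $s\neq d$.

The ramification group $I^{(d)}$ acts on $\cL$ by a character $\xi_b$ that depends only on $b$. These characters are pairwise distinct, since $\cL_{\psi((b-b')z^d)}$ has slope $d$ for $b\neq b'$. All the slopes of $M_d\otimes\cL$ are equal to $d$ unless $\xi_b^{-1}$ occurs in $M_d$, and this excludes finitely many $b$. The formula now follows from \eqref{eq-gos}. Positivity holds because $d\geq 2$. The last assertion follows by additivity over the perverse cohomology sheaves.
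\end{proof}

\begin{lem}\label{lem-nonzero}
Let $A\neq 0$ be a complex on $\Aa^n$. The set of $b\in k^n$ such that
\[
R\Gamma_c(\Aa^n,A\otimes\cL_{\psi(b_1x_1^d+\dots+b_nx_n^d)})\neq 0
\]
is Zariski dense.
\end{lem}

\begin{proof}
Suppose first that $n=1$. The compactly supported cohomology of a perverse sheaf on $\Aa^1$ lies in degrees $0$ and $1$, so the spectral sequence of the perverse filtration degenerates. It is thus enough that one perverse cohomology sheaf of the twist have non-zero Euler--Poincar\'e characteristic. By Lemma \ref{lem-one}, this is the case for all but finitely many $b$.

In general, let $\pi\colon\Aa^n\to\Aa^{n-1}$ forget $x_1$, and choose $y\in k^{n-1}$ such that $A$ is non-zero on $\pi^{-1}(y)$. For all but finitely many $b_1$, the complex $\pi_!(A\otimes\cL_{\psi(b_1x_1^d)})$ has a non-zero stalk at $y$. We conclude by induction on $n$.
\end{proof}

\subsection{The singular locus}
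Let $V$ be the vector space spanned by the powers $l^j$, where $l$ is a linear form and $1\leq j<d$. It contains the linear forms. If $p>d$, it consists of all polynomials of degree $<d$ without constant term. Put $E=W\oplus V$. For a complex $A$ on $\Aa^n$, define a complex on $E$ by
\[
K_A=\mathrm{pr}_{2!}(\mathrm{pr}_1^*A\otimes\cL_{\psi(f(x))}),
\]
where $(x,f)$ are the coordinates on $\Aa^n\times E$. Its stalk at $f$ is $R\Gamma_c(\Aa^n,A\otimes\cL_{\psi(f)})$.

Evaluation defines a closed immersion $\iota\colon\Aa^n\to E^\vee$, and $K_A[\dim E]=\FT(\iota_*A)$. Hence $A\mapsto K_A[\dim E]$ is exact on perverse sheaves and preserves simple objects.

\begin{theo}\label{th-sing}
Let $A\neq 0$ be a perverse sheaf on $\Aa^n$. The locus where $K_A$ is not lisse has the form $\Delta(A)\times V$, where $\Delta(A)\subset W$ is a hypersurface, possibly empty, of degree $\ll c(A)$. Outside this locus, $K_A$ is a local system in degree $0$, of rank $e(A)$ with $1\leq e(A)\ll c(A)$. Finally, $\Delta(A)$ is the union of the hypersurfaces attached to the Jordan--H\"older factors of $A$.
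\end{theo}

\begin{proof}
A perverse sheaf is lisse on an open subset of $E$ if and only if all its Jordan--H\"older factors are. By (C1) we have $c(K_A)\ll c(A)$, so the upper bounds follow from (C3). It remains to treat the case of a simple $A$.

\textbf{Step 1.} Let $f\in E(k)$. By Lemma \ref{lem-nonzero} applied to $A\otimes\cL_{\psi(f)}$, the complex $K_A$ has non-zero stalks on a dense subset of an affine subspace through $f$. Hence the support of $K_A$ is all of $E$.

Let $j\colon U\to E$ be the largest open set on which $K_A$ is lisse. Since $K_A[\dim E]$ is simple, it is the intermediate extension of $\cG[\dim E]$, where $\cG$ is a local system on $U$ of some rank $e\geq 1$. By the purity of the branch locus, $Z=E-U$ is a hypersurface or is empty.

Let $\chi(f)$ be the Euler--Poincar\'e characteristic of the stalk of $K_A$ at $f$. Then $\chi=e$ on $U$. Let $Z_0$ be an irreducible component of $Z$. Near the generic point of $Z_0$, the complex $K_A$ is the ordinary direct image sheaf of $\cG$, and its stalk at that point is the space of inertia invariants. This is a proper subspace, since $K_A$ is not lisse there. Hence there is a dense open subset $Z_0'\subset Z_0$, disjoint from the other components of $Z$, on which $\chi<e$.

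\textbf{Step 2.} Let $f\in Z_0'(k)$, let $l\neq 0$ be a linear form and let $1\leq i<d$. We claim that $f+al^i\in Z_0$ for all $a\in k$. Consider the plane
\[
\Pi=\{f+bl^d+al^i\},
\]
with coordinates $(b,a)$. The claim is clear if $\Pi\subset Z_0$, so assume otherwise. Since $f$ lies on no other component of $Z$, the plane $\Pi$ is not contained in $Z$. The generic value of $\chi$ on $\Pi$ is therefore $e$.

Put $B=l_!(A\otimes\cL_{\psi(f)})$, a complex on $\Aa^1$. By the projection formula,
\[
\chi(f+bl^d+al^i)=\chi_c(\Aa^1,B\otimes\cL_{\psi(bz^d+az^i)}).
\]
By Lemma \ref{lem-one}, there is a finite set $S$ such that this number equals $e$ for all $b\notin S$ and \emph{all} $a$.

Now $\Pi\cap Z_0$ is a curve through the origin. Let $T$ be one of its irreducible components through the origin. A dense open subset of $T$ lies in $Z_0'$, where $\chi<e$. Hence $T\subset S\times\Aa^1$, which forces $T$ to be the line $b=0$. This proves the claim.

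\textbf{Step 3.} By density, $Z_0$ is stable under translation by all multiples of all the $l^i$. These span $V$, so $Z_0$ is the product of a hypersurface in $W$ with $V$.
\end{proof}

For $Q\notin\Delta(A)$, let $\cF_Q(A)$ be the restriction of $K_A$ to the set of polynomials $Q+a$ with $a$ a linear form. It is a local system of rank $e(A)$ on the dual affine space, which we identify with $\Aa^n$. By definition, $\FT(A\otimes\cL_{\psi(Q)})=\cF_Q(A)[n]$.

\subsection{Slopes}

\begin{prop}\label{pr-slopes}
For $Q\notin\Delta(A)$, the restriction of $\cF_Q(A)$ to any line has slopes at most $d/(d-1)$ at infinity.
\end{prop}

\begin{proof}
Parameterize the line by $t\mapsto a+tl$ and put $B=l_!(A\otimes\cL_{\psi(Q+a)})$. The restriction of $\cF_Q(A)[1]$ to the line is $\FT(B)$. In particular, $B$ is perverse. Let $s_1,\dots,s_r$ be its slopes at infinity.

Whenever $Q+bl^d\notin\Delta(A)$, we have $\chi_c(\Aa^1,B\otimes\cL_{\psi(bz^d)})=e(A)$. This applies to $b=0$, hence to all but finitely many $b$. Comparing \eqref{eq-gos} with Lemma \ref{lem-one} gives $\sum s_i=\sum\max(s_i,d)$, so $s_i\geq d$ for all $i$.

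By Laumon's principle of stationary phase \cite[Prop.\,2.3.3.1 and Th.\,2.4.3]{Lau}, each slope of $\FT(B)$ at infinity is either at most $1$ or of the form $s_i/(s_i-1)$ with $s_i>1$. The result follows.
\end{proof}

\section{Restriction to a curve}\label{sec-curve}

In this section, $H\subset\Pp^n$ is the hyperplane at infinity. We say that a local system on $\Aa^n$ \emph{has small slopes} if its restriction to every line has slopes at most $2$ at infinity. This property is stable under duals, direct sums and restriction to affine subspaces.

\subsection{Bounds for the different}

\begin{defi}
Let $X$ be a smooth connected variety over $k$, let $D$ be an effective divisor, and let $Y\to X-D$ be finite \'etale. Let $\cB$ be the integral closure of $\cO_X$ in $Y$, and let $\cB^\vee$ be its dual for the trace form. We say that $Y$ \emph{has different bounded by $D$} if $\cB^\vee\subset\cB(D)$.
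\end{defi}

Both sheaves are reflexive, so this is a condition in codimension one. It says that the different of the normalization of $X$ in $Y$ is at most the inverse image of $D$.

Let $\cF$ be a local system on $\Aa^n$. Choose a lattice in $\cF$ over the ring of integers of a finite extension of $\mathbf{Q}_\ell$, and let $\cF_m$ be its reduction modulo $\ell^m$. Let $Y_m\to\Aa^n$ be the connected Galois covering whose group is the monodromy group of $\cF_m$.

\begin{lem}\label{lem-diff}
Suppose that $\cF$ has small slopes. At the generic point of $H$, the breaks of $\cF_m$ for the non-logarithmic filtration of Abbes and Saito are at most $3$. The covering $Y_m$ has different bounded by $3nH$.
\end{lem}

\begin{proof}
By a theorem of Saito (\cite[Prop.\,3.8 and Cor.\,3.9]{Sa}, see also \cite[\S3.1]{HT1}), the largest non-logarithmic break along $H$ is preserved by restriction to a smooth curve that meets $H$ transversally at a general point, with a general tangent direction. On a curve, the non-logarithmic breaks are the slopes plus one. Taking the curve to be a line proves the first assertion.

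Let $K$ be the completion of $k(\Pp^n)$ along $H$, with uniformizer $x$, and let $L/K$ be the extension defined by $Y_m$. We show that $x^3$ kills $\Omega_{\cO_L/\cO_K}$ (compare \cite[\S7]{AS}). Write $\cO_L=\cO_K[z_1,\dots,z_s]/J$. As both rings are regular, $J/J^2$ is free of rank $s$. Let $f_1,\dots,f_s\in J$ lift a basis. The $J$-adic completion of $\cO_K[z]$ is then free of rank $[L:K]$ over $\cO_K[[f_1,\dots,f_s]]$.

For rational $a>3$, consider the affinoid $X^a$ defined in the unit polydisc by the conditions $|g|\leq|x|^a$ for $g\in J$. The map $f=(f_1,\dots,f_s)$ from $X^a$ to the polydisc of radius $|x|^a$ is finite and flat of degree $[L:K]$. By the definition of the filtration \cite[\S3.1]{AS}, the first assertion means that $X^a$ has $[L:K]$ geometric connected components. So $f$ is an isomorphism on each of them. Its inverse takes values in the unit polydisc. By Cauchy's inequality, the inverse of the Jacobian matrix $(\partial f_i/\partial z_j)$, evaluated in $\cO_L$, has entries of absolute value at most $|x|^{-a}$. The cokernel of this matrix is $\Omega_{\cO_L/\cO_K}$, and letting $a$ tend to $3$ proves the claim.

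The normalization of $\Pp^n$ in $Y_m$ is smooth over $k$ in codimension one. Hence $\Omega_{\cO_L/\cO_K}$ is also the cokernel of a Jacobian matrix of size $n$, whose determinant generates the different. Since this cokernel is killed by $x^3$, the determinant divides $x^{3n}$.
\end{proof}

\begin{lem}\label{lem-restrict}
Suppose that $Y\to X-D$ has different bounded by $D$. Let $X'\subset X$ be a smooth connected divisor not contained in $D$. Then the restriction of $Y$ to $X'-D$ has different bounded by $D|_{X'}$.
\end{lem}

\begin{proof}
Let $\eta$ be a point of codimension one of $X'$, and let $x$ be an equation of $D$ at $\eta$. The ring $\cO_{X,\eta}$ is regular of dimension two, so the reflexive module $\cB_\eta$ is free. If $G$ is the matrix of the trace form in a basis, the assumption says that $xG^{-1}$ has entries in $\cO_{X,\eta}$. Since $G$ is invertible at the generic point of $X'$, the order $R=\cB_\eta\otimes\cO_{X',\eta}$ satisfies $xR^\vee\subset R$. Its normalization $\widetilde R$ then satisfies
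\[
x\widetilde R^\vee\subset xR^\vee\subset R\subset\widetilde R.\qedhere
\]
\end{proof}

\subsection{A Lefschetz theorem}

\begin{lem}\label{lem-surface}
Let $S$ be a smooth connected projective surface and $D$ an effective divisor on $S$. Let $C\subset S$ be a smooth connected curve, not contained in $D$, such that $C^2>2\,C\cdot D$. Let $Y\to S-D$ be a connected Galois covering with different bounded by $D$. Then the restriction of $Y$ to $C-D$ is connected.
\end{lem}

\begin{proof}
Let $\rho\colon\widetilde S\to\overline Y$ be the minimal resolution of the normalization of $S$ in $Y$, and let $\tau\colon\widetilde S\to S$ be the induced map. The Jacobian divisor of $\tau$ minus $\tau^*D$ is a divisor $G$, supported above $D$, in the class of $K_{\widetilde S}-\tau^*(K_S+D)$. The assumption on the different gives $\rho_*G\leq 0$. By minimality, $G$ has non-negative degree on each exceptional curve of $\rho$. The intersection form on these curves is negative definite, and it follows that $G\leq 0$.

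Suppose that the restriction of $Y$ to $C-D$ has $N$ connected components. They all have the same degree $m$, and $\deg\tau=mN$. Let $C_1\subset\widetilde S$ be the closure of one of them. It is not a component of $G$, so
\[
K_{\widetilde S}\cdot C_1\leq m\,(K_S+D)\cdot C.
\]
The map $C_1\to C$ is separable. By the Riemann--Hurwitz formula, the arithmetic genus of $C_1$ satisfies
\[
2p_a(C_1)-2\geq m(2g(C)-2)=m\,(K_S+C)\cdot C.
\]
The adjunction formula therefore gives $C_1^2\geq m(C^2-C\cdot D)>mC^2/2$.

On the other hand, $(\tau^*C)^2=mNC^2>0$ and $\tau^*C\cdot C_1=mC^2$. The Hodge index theorem gives $C_1^2\leq mC^2/N$. Hence $N<2$.
\end{proof}

\begin{prop}\label{pr-lef}
Let $C$ be a test curve and $\cF$ a local system on $\Aa^n$ with small slopes. The groups $\pi_1(C)$ and $\pi_1(\Aa^n)$ have the same image in the monodromy representation of $\cF$. The slopes of $\cF|_C$ at infinity are $<6n$.
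\end{prop}

\begin{proof}
We may assume that $n\geq 2$. Let $X_j\subset\Pp^n$ be the intersection of the first $j$ hypersurfaces that define $C$. By Lemmas \ref{lem-diff} and \ref{lem-restrict}, the restriction of $Y_m$ to $X_j-H$ has different bounded by $3nH$. We show by induction on $j$ that it is connected.

Assume this for some $j\leq n-2$. Cut $X_j$ by general hyperplanes to obtain a smooth connected surface $S$, and put $C'=S\cap X_{j+1}$, a smooth connected curve. The restriction of $Y_m$ to $S-H$ is connected by Bertini's theorem \cite[Th.\,6.3]{Jo}. It has different bounded by $D=3nH|_S$ by Lemma \ref{lem-restrict}. Since $C'$ is linearly equivalent to $(6n+1)H|_S$, we have $C'^2>2\,C'\cdot D$. By Lemma \ref{lem-surface}, the covering $Y_m$ is connected over $C'-H$, hence over $X_{j+1}-H$.

So $Y_m$ is connected over $C$ for every $m$, and the first assertion follows by compactness.

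Let $\Gamma$ be the inertia group of $Y_m$ at a point at infinity of $C$. The valuation of the different, normalized by a uniformizer of the base, is
\[
\int_{-1}^{\infty}\bigl(1-|\Gamma^v|^{-1}\bigr)\,dv
\]
by \cite[Ch.\,IV, Prop.\,4 and \S3]{Se}. It is at most $3n$, because the closure of $C$ is transversal to $H$. If $s$ is a break, the integral is at least $(s+1)/2$. Hence $s<6n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-2}]
The functor $A\mapsto\cF_Q(A)$ is exact and fully faithful, and it preserves simple objects, because it is induced by an equivalence of categories of perverse sheaves. Its values have small slopes by Proposition \ref{pr-slopes}. Apply Proposition \ref{pr-lef} to $\cF_Q(A)\oplus\cF_Q(A')$. It shows that restriction to $C$ preserves morphisms and irreducibility, and it gives the bound on the slopes.

The formation of $K_A$, hence that of $\Delta(A)$, commutes with extension of $k$. So a generic $Q$ lies outside $\Delta(A)$ for every $A$ defined over $k$. Since extension of an algebraically closed base field is exact and fully faithful on perverse sheaves, the last assertion follows.
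\end{proof}

\subsection{Complexity and rank}

\begin{prop}\label{pr-rank}
A local system $\cF$ on $\Aa^n$ with small slopes satisfies $c(\cF)\ll\rank(\cF)$, with an implied constant that depends only on $n$.
\end{prop}

\begin{proof}
Hu and Teyssier \cite[Th.\,1.3]{HT1} prove that there are universal polynomials $b_i$ with non-negative coefficients such that
\[
\dim H^i(\Aa^m,\cG)\leq b_i(\lambda)\rank(\cG)\qquad(0\leq i\leq m)
\]
for every local system $\cG$ on $\Aa^m$. Here $\lambda$ is the largest logarithmic break of $\cG$ at the generic point of the hyperplane at infinity. It does not exceed the largest non-logarithmic break. By Lemma \ref{lem-diff}, we have $\lambda\leq 3$ when $\cG$ is the dual of the restriction of $\cF$ to an affine subspace. We conclude by Poincar\'e duality.
\end{proof}

By Fourier inversion, (C1) and Proposition \ref{pr-rank}, we get $c(A)\ll c(\cF_Q(A))\ll e(A)$. Together with Theorem \ref{th-sing} and Proposition \ref{pr-slopes}, this completes the proof of Theorem \ref{th-1}.

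\section{Counting sheaves}\label{sec-count}

In this section, $k$ is an algebraic closure of $\Ff_q$. A sheaf over $k$ is \emph{$\Fr_q$-fixed} if it is isomorphic to its inverse image by the Frobenius relative to $\Ff_q$. Sheaves are counted up to isomorphism over $k$.

\subsection{The projective line}

\begin{prop}\label{pr-line}
Let $N$ be an effective divisor of degree $\nu\geq 1$ on $\Pp^1$, defined over $\Ff_q$. There are at most $\nu^{r-1}q^{r\nu}$ irreducible $\Fr_q$-fixed local systems of rank $r$ on $(\Pp^1-N)_k$ with Artin conductor at most $N$.
\end{prop}

\begin{proof}
Let $F=\Ff_q(t)$, let $\mathbb{A}$ be its ring of ad\`eles, and fix an id\`ele $a$ of degree $1$. Each of our local systems descends to a Weil sheaf. After a constant twist, its determinant is trivial on $a$, hence of finite order \cite[1.3.4]{D2}.

By Lafforgue's theorem \cite[Th.\,VI.9 and Cor.\,VII.5]{Laf}, this sheaf corresponds to a cuspidal representation of $\GL_r(\mathbb{A})$ with the same conductor and with central character trivial on $a$. By \cite{JPSS}, the representation has a non-zero vector fixed by the group $K_1(N)$ of integral invertible matrices whose last row is $(0,\dots,0,1)$ modulo $N$. Distinct sheaves give distinct representations. It is therefore enough to bound the dimension of the space of cuspidal functions $\varphi$ on
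\[
\GL_r(F)\backslash\GL_r(\mathbb{A})/K_1(N)a^{\mathbf{Z}}.
\]

Each point of this set is represented by a pair $(\cE,\lambda)$, where $\cE=\bigoplus\cO(d_i)$ with $d_1\geq\dots\geq d_r=0$, and $\lambda\colon\cE\to\cO_N$ is a surjection. Suppose that $d_i-d_{i+1}\geq\nu-1$ for some $i$. Write $\cE=\cE'\oplus\cE''$, where $\cE'$ is the sum of the first $i$ summands. The function $\varphi$ is invariant under the principal congruence subgroup of level $N$. So its constant term at $(\cE,\lambda)$ along the corresponding parabolic subgroup is an average over the group
\[
H^1\bigl(\Pp^1,\mathscr{H}om(\cE'',\cE')(-N)\bigr).
\]
This group is zero. Hence $\varphi(\cE,\lambda)$ equals that constant term, which vanishes.

Thus $\varphi$ is supported on at most $\nu^{r-1}$ bundles $\cE$. Each of them has at most $q^{r\nu}$ maps to $\cO_N$.
\end{proof}

\begin{lem}\label{lem-push}
Let $U\subset\Pp^1$ be a dense open subset and $\phi\colon Y\to U$ a geometrically connected finite \'etale covering of degree $\theta$, both defined over $\Ff_q$. For each irreducible $\Fr_q$-fixed local system $L$ on $Y_k$, choose an irreducible local system $M_L\subset\phi_*L$. Then:
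\begin{enumerate}
\item $M_L$ is $\Fr_{q^{\theta!}}$-fixed, and $\rank L\leq\rank M_L\leq\theta\rank L$;
\item the map $L\mapsto M_L$ is at most $\theta$-to-one on isomorphism classes;
\item the sum of the Swan conductors of $M_L$ is at most $\theta\rank(L)\chi_c(U_k)-\chi_c(Y_k,L)$.
\end{enumerate}
\end{lem}

\begin{proof}
By adjunction, $L$ is a quotient of $\phi^*M$ for every irreducible $M\subset\phi_*L$. This gives the inequalities between ranks. It also shows that $\phi_*L$ has at most $\theta$ isomorphism classes of irreducible subsheaves. Frobenius permutes them, which proves (1).

If $M_L\simeq M$, then $L$ is an irreducible quotient of $\phi^*M$ of rank at least $\rank(M)/\theta$. This proves (2). By the Grothendieck--Ogg--Shafarevich formula, the expression in (3) is the sum of the Swan conductors of $\phi_*L$.
\end{proof}

\subsection{The upper bound}
Take $d=2$ if $p\neq 2$ and $d=3$ if $p=2$. In this subsection, all constants depend only on $n$.

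Let $A$ be a simple $\Fr_q$-fixed perverse sheaf on $X_k$ with $c_u(A)\leq c$. Its intermediate extension to $\Pp^n$ is simple and $\Fr_q$-fixed, and it determines $A$. It is a Jordan--H\"older factor of ${}^{\mathfrak p}\mathscr{H}^0(u_!A)$, so it has complexity $\ll c$ by (C2). It is determined by its restriction to any of the $n+1$ standard affine charts that meets its support. By (C1), we may therefore assume that $X=\Aa^n$.

Let $q_1$ be the smallest power of $q$ larger than $\gamma c$, where $\gamma\geq 1$ is a constant to be chosen. Then $q_1\leq\gamma cq$. A hypersurface of degree $<q_1$ in an affine space cannot contain all the $\Ff_{q_1}$-points. For $\gamma$ large enough, this has two consequences.
\begin{itemize}
\item There is a test curve $C$ over $\Ff_{q_1}$. Indeed, the tuples of equations that do not define a test curve lie in a closed subscheme, defined over $\mathbf{Z}$, of the parameter space. By Bertini's theorem, this subscheme contains no fiber over $\operatorname{Spec}\mathbf{Z}$. In each characteristic, it is thus contained in a hypersurface of bounded degree.
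\item For each of our sheaves $A$, there is $Q\in W(\Ff_{q_1})$ outside $\Delta(A)$, by Theorem \ref{th-1}.
\end{itemize}

Fix $C$, and choose $Q$ for each $A$. By Theorems \ref{th-1} and \ref{th-2}, the local system $L=\cF_Q(A)|_C$ is irreducible, of rank $\ll c$, with slopes $<6n$. It is $\Fr_{q_1}$-fixed, because $Q$, $C$ and the Fourier transform are defined over $\Ff_{q_1}$. The pair $(Q,L)$ determines $A$.

One of the coordinate functions has non-zero differential on $C$. It defines a separable map $\phi$, of degree $\theta\ll 1$, from the closure of $C$ to $\Pp^1$. Let $U\subset\Pp^1$ be the complement of the branch points of $\phi$ and of the images of the points at infinity. The genus of $C$ and the number of points of $\Pp^1-U$ are bounded. So $Y=\phi^{-1}(U)$ satisfies $|\chi_c(Y_k,L)|\ll c$.

By Lemma \ref{lem-push}, the sheaves $M_L$ attached to the $L|_Y$ are $\Fr_{q_1^{\theta!}}$-fixed and have rank at most $R\ll c$. Their Artin conductors are bounded by a single multiple $N$ of the divisor $\Pp^1-U$, of degree $\nu\ll c$. Proposition \ref{pr-line} now gives
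\[
N_{\Aa^n}(q,c)\leq q_1^{\dim W}\cdot\theta\cdot R\,\nu^{R}\,q_1^{\theta!\,R\nu}.
\]
The logarithm of the right-hand side is $\ll c^2\log q_1\ll c^2\log(cq)$. This proves the first part of Theorem \ref{th-3}.

\subsection{The lower bound}
Fix a smooth projective curve of genus $2$ over $\Ff_p$, and let $\phi$ be its hyperelliptic map to $\Pp^1$. By a theorem of Yu \cite[Th.\,1.1]{Yu}, for each $r\geq 1$, the number of irreducible $\Fr_q$-fixed local systems of rank $r$ on this curve is asymptotic to $q^{r^2+1}$ as the power $q$ of $p$ tends to infinity.

Apply Lemma \ref{lem-push} over the complement of the branch points, of which there are at most six. For large $q$, we obtain at least $q^{r^2}$ irreducible $\Fr_{q^2}$-fixed local systems on an open subset of $\Pp^1$, whose ranks and Swan conductors are $\ll r$. View $\Pp^1$ as a line in $\Pp^n$. By \cite[Th.\,7.3]{SFFK}, the intermediate extensions of these local systems have complexity at most $\gamma_0r$, where $\gamma_0$ is an absolute constant.

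If $c\geq\gamma_0$, we take $r=\lfloor c/\gamma_0\rfloor$ and get $\log N_{\Pp^n}(q^2,c)\gg c^2\log q$. If $c<\gamma_0$, the skyscraper sheaves at rational points already give the bound. This completes the proof of Theorem \ref{th-3}.

\section{Applications}\label{sec-app}

We fix an isomorphism $\Ql\simeq\mathbf{C}$ and write $t_A$ for the trace function of $A$. We extend $\psi$ to $\Ff_q$ by means of the trace.

\subsection{Exponential sums without exceptional frequencies}

\begin{cor}\label{cor-sums}
Let $A\neq0$ be a perverse sheaf on $\Aa^n$ over $\Ff_q$, mixed of weights $\leq 0$. Let $Q\in W(\Ff_q)$ lie outside $\Delta(A)$. Then
\[
\Bigl|\sum_{x\in\Ff_q^n}t_A(x)\,\psi(Q(x)+g(x))\Bigr|\leq e(A)\ll c(A)
\]
for every linear form $g$. If $p>d$, the same holds for every polynomial $g$ of degree $<d$.
\end{cor}

\begin{proof}
We may assume that $g(0)=0$. By Theorem \ref{th-sing}, the cohomology of $A\otimes\cL_{\psi(Q+g)}$ with compact support is concentrated in degree $0$ and has dimension $e(A)$. It has weights $\leq 0$ by \cite{D2}. We conclude by the trace formula.
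\end{proof}

With the normalization of weights for perverse sheaves, this is square-root cancellation.

\subsection{The field of traces}

\begin{cor}\label{cor-field}
Let $X$ be smooth and geometrically connected over $\Ff_q$, with an immersion $u\colon X\to\Pp^n$. Let $\cF$ be a geometrically irreducible local system on $X$, with trivial determinant and $c_u(\cF)\leq c$. The field generated by the Frobenius traces of $\cF$ has degree at most $(cq)^{O(c^2)}$ over $\mathbf{Q}$, where the implied constant depends only on $n$.
\end{cor}

\begin{proof}
By Deligne's theorem (see \cite{EK}), this field is a number field. By Drinfeld's theorem \cite{Dr}, each of its embeddings $\sigma$ into $\Ql$ defines a companion $\cF^\sigma$, which is again geometrically irreducible with trivial determinant. These companions are pairwise non-isomorphic, and they have complexity $\ll c$ by \cite[Th.\,6.39]{SFFK}. A geometric isomorphism class contains at most $\rank(\cF)\leq c$ sheaves with trivial determinant. The result follows from Theorem \ref{th-3}.
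\end{proof}

\subsection{Random functions}
Fouvry, Kowalski and Michel \cite{FKM} used their count to show that a random function of one variable is far from the trace functions of small conductor. Here is a version in any dimension.

\begin{cor}
Let $X$ be a variety over $\Ff_q$ with an immersion $u\colon X\to\Pp^n$. Let $(\varepsilon_x)_{x\in X(\Ff_q)}$ be independent uniform random signs. With probability at least $1-1/q$, every geometrically simple perverse sheaf $A$ on $X$ satisfies
\[
\Bigl|\sum_{x\in X(\Ff_q)}\varepsilon_x\,t_A(x)\Bigr|\ll c_u(A)\sqrt{\log(q\,c_u(A))}\,\Bigl(\sum_{x\in X(\Ff_q)}|t_A(x)|^2\Bigr)^{1/2},
\]
with an implied constant that depends only on $n$.
\end{cor}

\begin{proof}
The geometric isomorphism class of $A$ determines $t_A$ up to a scalar. For a fixed class, Hoeffding's inequality shows that the left-hand side exceeds $\lambda\|t_A\|_2$ with probability at most $4e^{-\lambda^2/4}$. For the classes of complexity $c$, take $\lambda^2=\gamma c^2\log(cq)$ with $\gamma$ large in terms of $n$. Summing over these classes with Theorem \ref{th-3}, and then over $c\geq 1$, gives the result.
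\end{proof}

\end{document}
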